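\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pot}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Canonical currents across the walls of the big cone]{Optimal regularity of Calabi--Yau and K\"ahler--Einstein currents across the walls of the big cone}
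\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Calabi--Yau currents and negatively curved K\"ahler--Einstein currents in big classes on a compact K\"ahler manifold are $C^{1,1}$ functions of the class and of the boundary coefficients, in the smooth topology on compact subsets of the ample locus away from the boundary divisor. This holds on the entire big cone, in particular across flops, flips and divisorial contractions, with no hypothesis on the singularities that form. The regularity is optimal. The derivative of the Calabi--Yau current gives every real $(1,1)$-class an $L^2$ harmonic representative on the ample locus, which vanishes exactly on the span of the divisors in the non-K\"ahler locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Yau's theorem \cite{Yau} attaches a K\"ahler metric to each K\"ahler class once a volume form is prescribed, and the implicit function theorem shows that this metric varies smoothly with the class. Boucksom, Eyssidieux, Guedj and Zeriahi \cite{BEGZ} extended the existence theory to big classes, where the solution is a closed positive current. Its potential is locally H\"older continuous on the ample locus \cite{DDG}, and Guyett and Mc Gowan \cite{GM} recently proved that it is smooth there; see also \cite{Sm}. Every big class therefore carries a K\"ahler metric on its ample locus.

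The dependence of this metric on the class is a different matter. The big cone is crossed by walls, possibly infinitely many, along which the ample locus jumps. For adjoint classes these walls record the flips, flops and divisorial contractions of the minimal model program. In general there is no model on which the metrics have controlled singularities, and no linear theory to which the implicit function theorem could be applied. This leads to the following question.

\medskip
\noindent\textbf{Question.} \emph{How regular is the solution of the complex Monge--Amp\`ere equation as a function of the big class? In particular, is it differentiable across a wall?}
\medskip

Continuity is known in several forms. Ricci-flat metrics converge smoothly on the ample locus when their classes approach a big and nef class \cite{To1,CT}, and they pass through flops continuously in the Gromov--Hausdorff sense in the settings of \cite{RZ,Song}. Stability estimates in weak norms, in which the big class may vary, are given in \cite{DV}. For special isolated singularities, gluing constructions describe the metrics near a wall \cite{Joyce,AS}. We know of no general differentiability result, even at the boundary of the K\"ahler cone. The total mass is better understood: the volume is $C^1$ on the big cone by \cite{BFJ,LM,WN} in the projective case, and it is locally $C^{1,1}$ on every compact K\"ahler manifold by Tosatti's proof of the transcendental Morse inequality, combined with an observation of Cao and Tosatti \cite[Corollary 1.2]{To2}.

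We show that the metric itself is $C^{1,1}$ in the class. Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, let $D=D_1\cup\dots\cup D_N$ be a possibly empty union of prime divisors, and let $s_j$ be a defining section of $D_j$, measured in a smooth hermitian metric. For $a$ in an open set $A\subset\R^m$, consider
\begin{itemize}
\item smooth closed real $(1,1)$-forms $\theta_a$, affine in $a$, representing big classes of volume $\Vol(a)$;
\item functions $F_a=G_a-\sum_j d_j(a)\log|s_j|^2$ with $e^{F_a}\in L^1(X,\omega^n)$, where $G_a\in C^\infty(X)$ and $d_j(a)\in\R$ are affine in $a$.
\end{itemize}
Fix $\lambda\in\{0,1\}$. Let $u_a$ be the $\theta_a$-plurisubharmonic function with minimal singularities for which $T_a=\theta_a+\pot u_a$ solves
\begin{equation}\label{MA}
\langle T_a^n\rangle=f_a\,\omega^n,\qquad f_a=e^{\lambda u_a+F_a+c(a)}.
\end{equation}
If $\lambda=1$ we take $c=0$. If $\lambda=0$ we take $c(a)=\log\Vol(a)-\log\int_Xe^{F_a}\omega^n$ and normalize $\sup_Xu_a=0$.

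\begin{theorem}\label{main}
Let $a_0\in A$ and let $W\Subset\Amp(\theta_{a_0})\setminus D$ be open. There is a ball $B$ centered at $a_0$ such that, for every $k\ge0$, the map
\[
B\ni a\longmapsto T_a|_W\in C^k(W)
\]
is differentiable with Lipschitz derivative. The same holds for $u_a$ if $\lambda=1$, and for $u_a-u_a(x_0)$ with $x_0\in W$ if $\lambda=0$.
\end{theorem}

In every dimension $n\ge2$, the map can fail to be twice differentiable; see Example \ref{sharp}. The same example shows that the positive part of the divisorial Zariski decomposition need not be differentiable even once, so the restriction to compact subsets of the ample locus is essential.

Fix a smooth positive volume form $\mu$ of mass one. For a big class $\alpha$, write $T_\alpha\in\alpha$ for the current with $\langle T_\alpha^n\rangle=\Vol(\alpha)\mu$. Theorem \ref{main} allows us to define on $\Amp(\alpha)$
\[
H_\alpha(\gamma)=\frac{d}{dt}\Big|_{t=0}T_{\alpha+t\gamma},\qquad\gamma\in H^{1,1}(X,\R).
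\]
This is linear in $\gamma$ and locally Lipschitz in $\alpha$.

\begin{cor}\label{CY}
For every big class $\alpha$, every open $W\Subset\Amp(\alpha)$ and every $k$, we have
\[
\|T_{\alpha+\gamma}-T_\alpha-H_\alpha(\gamma)\|_{C^k(W)}\le C|\gamma|^2
\]
for all small $\gamma$. In particular, the Ricci-flat metrics of a compact Calabi--Yau manifold have such an expansion at every big class on the boundary of the K\"ahler cone. On the two sides of a flop, the Ricci-flat metrics of the two manifolds form a single $C^{1,1}$ family.
\end{cor}

\begin{cor}\label{pairs}
Let $\Delta_a=\sum_ja_jD_j$. On any open set of coefficients for which $(X,\Delta_a)$ is klt and $K_X+\Delta_a$ is big, the K\"ahler--Einstein current of $(X,\Delta_a)$ is $C^{1,1}$ in $a$ in the sense of Theorem \ref{main}, including at the coefficients where the log canonical model changes.
\end{cor}

The derivative $H_\alpha$ gives a Hodge theory on the incomplete K\"ahler manifold $(\Amp(\alpha),T_\alpha)$.

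\begin{theorem}\label{hodge}
Let $\alpha$ be big and let $\gamma\in H^{1,1}(X,\R)$.
\begin{enumerate}
\item[(i)] The form $H_\alpha(\gamma)$ is closed and coclosed with respect to $T_\alpha$. It differs from a smooth representative of $\gamma$ by $\pot$ of a smooth function on $\Amp(\alpha)$.
\item[(ii)] It is square integrable, and
\[
\int_{\Amp(\alpha)}|H_\alpha(\gamma)|^2_{T_\alpha}\,\mu\le\liminf_{t\to0}\frac1{t^2}\log\frac{\Vol(\alpha)^2}{\Vol(\alpha+t\gamma)\Vol(\alpha-t\gamma)}<\infty.
\]
\item[(iii)] It vanishes identically if and only if $\gamma$ is a real linear combination of the classes of prime divisors contained in $X\setminus\Amp(\alpha)$.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) give a second-order form of the strict log-concavity of the volume studied in \cite{FX,LX}.

Our results build on the theorems of \cite{GM} and \cite{To2} and do not reprove either. They are interior estimates, and they do not describe the metrics near the non-K\"ahler locus. We do not treat positive Ricci curvature, and we have not determined at which walls second derivatives exist.

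The proof has three ingredients. First, the average of the solutions at $a+b$ and $a-b$ is a subsolution at $a$, up to an error of size $|b|^2$. Concavity arguments of this kind are familiar for envelopes; see for instance \cite{BL}. The $C^{1,1}$ regularity of the volume is what makes the error quadratic.

Second, a subsolution with error $\epsilon$ stays within $O(\epsilon)$ of the solution in $L^1_{\rm loc}$. The usual stability estimates give only a fractional power of $\epsilon$. To obtain the linear rate when $\lambda=0$, we confine the maximum of the difference to a compact subset of the ample locus and apply the weak Harnack inequality there. The confining barrier solves an auxiliary equation whose density is large on a small set, a device familiar from \cite{LPT,GL}.

Third, Savin's small perturbation theorem \cite{Savin}, applied to the complex Monge--Amp\`ere equation as in \cite{Wang}, makes the smoothness given by \cite{GM} locally uniform in $a$. Interior estimates then turn the $L^1$ bound on second differences into $C^k$ bounds.

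Section \ref{s2} collects the results we use, constructs the barrier and proves concavity for $\lambda=1$. Section \ref{s3} proves the linear stability estimate. Section \ref{s4} establishes smooth convergence as the parameter varies. Section \ref{s5} estimates second differences, proves the results above and shows that they are sharp.

\section{Preliminaries and Initial Estimates}\label{s2}

For $u\in\PSH(X,\theta)$ we write $\MA_\theta(u)=\langle(\theta+\pot u)^n\rangle$ for the non-pluripolar Monge--Amp\`ere measure. We let $V_\theta$ be the largest nonpositive $\theta$-plurisubharmonic function, and we put $|E|=\int_E\omega^n$. The ample locus $\Amp(\theta)$ is the complement of the non-K\"ahler locus. There is a K\"ahler current in the class of $\theta$ with analytic singularities exactly along the non-K\"ahler locus \cite{Bou}.

\subsection{Results from Pluripotential Theory}
We use the following facts for a big class represented by $\theta$.

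\begin{enumerate}
\item[(R1)] If $0\le f\in L^p$ with $p>1$ and $\int_Xf\omega^n=\Vol(\theta)$, there is a unique $u\in\PSH(X,\theta)$ with $\sup_Xu=0$ and $\MA_\theta(u)=f\omega^n$. It satisfies $u\ge V_\theta-C$, where $C$ depends only on $\theta$, $\omega$, $p$ and an upper bound for $\|f\|_{L^p}$ \cite[Theorems 3.1 and 4.1]{BEGZ}. It is locally H\"older continuous on $\Amp(\theta)$ \cite[Theorem D]{DDG}. The equation $\MA_\theta(u)=e^uf\omega^n$ also has a unique solution with minimal singularities \cite[Theorem A]{DDL}.

\item[(R2)] Let $Z\supset X\setminus\Amp(\theta)$ be a proper analytic set. Suppose that the class contains a K\"ahler current with analytic singularities exactly along $Z$, whose potential is a sum of logarithmic terms and a smooth remainder on a log resolution. Suppose that $f$ in (R1) is positive and $\log f$ is locally H\"older on $X\setminus Z$. Suppose also that $\log f=F_+-F_-$, with $F_\pm$ quasi-plurisubharmonic on $X$ and $F_-$ locally bounded on $X\setminus Z$. Then $u$ is locally $C^{2,\beta}$ on $X\setminus Z$ for some $\beta>0$ \cite[Theorem 1.1]{GM}.

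\item[(R3)] The volume is locally $C^{1,1}$ on the big cone. Its derivative at $\alpha$ in the direction of a prime divisor vanishes if that divisor lies in $X\setminus\Amp(\alpha)$ \cite[Corollaries 1.2 and 1.3]{To2}. The function $\Vol^{1/n}$ is concave on the big cone \cite{Bou0}.
\end{enumerate}

\begin{lem}\label{mixed}
Let $v_i\in\PSH(X,\eta_i)$ satisfy $\MA_{\eta_i}(v_i)\ge g_i\omega^n$ for $i=0,1$. Let $0\le t\le1$, and let $\theta\ge(1-t)\eta_0+t\eta_1$ be smooth and closed. Then $v=(1-t)v_0+tv_1$ is $\theta$-plurisubharmonic and
\[
\MA_\theta(v)\ge\max\{g_0^{1-t}g_1^t,\ t^ng_1\}\,\omega^n.
\]
\end{lem}

\begin{proof}
Multilinearity of the non-pluripolar product and the mixed Monge--Amp\`ere inequality \cite[Propositions 1.4 and 1.11]{BEGZ} give
\[
\MA_\theta(v)\ge\big((1-t)g_0^{1/n}+tg_1^{1/n}\big)^n\omega^n.
\]
Both lower bounds follow from this.
\end{proof}

\begin{lem}\label{dom}
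Let $u,w\in\PSH(X,\theta)$. Suppose that $u$ has minimal singularities, $\MA_\theta(u)=f\omega^n$ and $\MA_\theta(w)\ge h\omega^n$. If $h>f$ almost everywhere on $\{u<w\}$, then $w\le u$.
\end{lem}

\begin{proof}
The comparison principle \cite[Corollary 2.3]{BEGZ} gives $\int_{\{u<w\}}(h-f)\omega^n\le0$. Hence $w\le u$ almost everywhere, and therefore everywhere.
\end{proof}

On a log resolution of $D$, the integrability of $e^{F_a}$ amounts to finitely many strict inequalities between exponents. Thus $e^{F_a}\in L^p$ for some $p>1$, and (R1) shows that $u_a$ is well defined.

\begin{lem}\label{smooth}
The function $u_a$ is smooth on $\Amp(\theta_a)\setminus D$, and $T_a$ is a K\"ahler form there.
\end{lem}

\begin{proof}
Apply (R2) with $Z=(X\setminus\Amp(\theta_a))\cup D$. The required K\"ahler current is obtained by adding a small positive multiple of $\sum_j\log|s_j|^2$ to the potential of a K\"ahler current singular along the non-K\"ahler locus. The density $f_a$ is in $L^p$, and its logarithm is locally H\"older off $Z$ by (R1). Take
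\[
F_-=\sum_j\max\{d_j(a),0\}\log|s_j|^2,\qquad F_+=\log f_a+F_-.
\]
Both functions are quasi-plurisubharmonic, so $u_a$ is locally $C^{2,\beta}$ off $Z$. Since $f_a>0$ there, $T_a$ is positive definite. Schauder theory applied to \eqref{MA} gives smoothness.
\end{proof}

\subsection{A Barrier Concentrated on Small Sets}
Fix $a_0\in A$ for the rest of the argument and put
\[
U=\Amp(\theta_{a_0})\setminus D.
\]
This is a connected open set of full measure. Choose $\phi\le0$, with analytic singularities exactly along the non-K\"ahler locus of $\theta_{a_0}$, such that $\theta_{a_0}+\pot\phi\ge2\delta\omega$ for some $\delta>0$. Set
\[
\theta_*=\theta_{a_0}-\delta\omega,\qquad V_*=V_{\theta_*}.
\]
The class of $\theta_*$ is big. Since $\phi\le V_*\le0$, the function $V_*$ is locally bounded on $U$.

Let $Q\subset A$ be a closed cube centered at $a_0$ on which $\theta_a\ge\theta_*$. For $a\in Q$, the current $\theta_a+\pot\phi$ is a K\"ahler current. Hence $u_a$ is smooth on $U$ by Lemma \ref{smooth}. Constants below may depend on these choices but not on $a\in Q$.

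There is a constant $C$ with $u_a\le C$ for all $a\in Q$. This needs proof only for $\lambda=1$. The functions $u_a-\sup_Xu_a$ are bounded in $L^1$, and $F_a$ is uniformly bounded on a fixed ball in $U$. Jensen's inequality on that ball gives $\Vol(a)\ge C^{-1}e^{\sup_Xu_a}$, as required.

Since $F_a$ is affine, $e^{F_a}$ is bounded by the sum of its values at the vertices of $Q$. Put $L=1+\sum_j\big|\log|s_j|^2\big|$, which belongs to every $L^q$ with $q<\infty$. We have $|F_a-F_{a'}|\le CL|a-a'|$. Differentiation under the integral sign shows that $\int_Xe^{F_a}\omega^n$ is smooth in $a$, so (R3) gives
\begin{equation}\label{cC11}
c\in C^{1,1}_{\rm loc}(A).
\end{equation}
In particular, there are $p>1$ and $g\in L^p$ with $g\ge1$ such that
\begin{equation}\label{g}
f_a\le g\qquad(a\in Q).
\end{equation}

\begin{lem}\label{barrier}
There is a constant $C_0$ with the following property. For every $M>0$ there is $\tau(M)>0$ such that, for every Borel set $E$ with $|E|\le\tau(M)$, some $\rho\in\PSH(X,\theta_*)$ satisfies
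\[
V_*-C_0\le\rho\le V_*,\qquad\MA_{\theta_*}(\rho)\ge M\mathbf 1_Eg\,\omega^n.
\]
\end{lem}

\begin{proof}
If $|E|$ is small enough, then $\|M\mathbf 1_Eg\|_{L^p}\le1$ and $\int_EMg\,\omega^n\le\Vol(\theta_*)$. Add a nonnegative constant to $M\mathbf 1_Eg$ so that its integral becomes $\Vol(\theta_*)$. The $L^p$ norm of the resulting density is bounded independently of $M$ and $E$. Let $\rho$ be the solution given by (R1) for the fixed form $\theta_*$.
\end{proof}

\subsection{Concavity of the Potentials for \texorpdfstring{$\lambda=1$}{lambda=1}}

\begin{lem}\label{concave}
Suppose that $\lambda=1$. Then $a\mapsto u_a(x)$ is concave on $Q$ for every $x\in U$. On the concentric cube $\frac12Q$ we have
\begin{equation}\label{lip}
|u_a-u_{a'}|\le C(1-V_*)|a-a'|\quad\text{on }U.
\end{equation}
\end{lem}

\begin{proof}
Let $a_t=(1-t)a+ta'$ and $v=(1-t)u_a+tu_{a'}$. By Lemma \ref{mixed},
\[
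\MA_{\theta_{a_t}}(v)\ge e^{v+F_{a_t}}\omega^n.
\]
This density exceeds $f_{a_t}$ almost everywhere on $\{u_{a_t}<v\}$. Lemma \ref{dom} gives $v\le u_{a_t}$, which is concavity.

At each vertex $a$ of $Q$ we have $u_a\ge V_{\theta_a}-C\ge V_*-C$. By concavity, $V_*-C\le u_a\le C$ for all $a\in Q$. A concave function on $Q$ is Lipschitz on $\frac12Q$ with constant bounded by a fixed multiple of its oscillation. This proves \eqref{lip}.
\end{proof}

\section{Linear Stability of Subsolutions}\label{s3}

In this section $\lambda=0$. Call an open set $W\Subset U$ \emph{large} if it is connected and $|X\setminus W|\le\tau(3)$, with $\tau$ as in Lemma \ref{barrier}. Every compact subset of $U$ lies in a large set.

\begin{prop}\label{stab}
Let $W$ be large and let $W\Subset W'\Subset U$. Suppose that $a\in Q$ satisfies
\begin{equation}\label{ell}
\Lambda^{-1}\omega\le T_a\le\Lambda\omega,\qquad|u_a|\le\Lambda\qquad\text{on }W'.
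\end{equation}
Let $0<\epsilon\le\frac12$, and let $v\in\PSH(X,\theta_a)$ be smooth on $U$ with
\[
\MA_{\theta_a}(v)\ge e^{-\epsilon}f_a\omega^n.
\]
Then, with $\ell=\sup_W(v-u_a)$,
\[
\|v-u_a-\ell\|_{L^1(W)}\le C\epsilon.
\]
The constant depends on $W$, $W'$ and $\Lambda$, but not otherwise on $a$, $v$ or $\epsilon$.
\end{prop}

\begin{proof}
\emph{Confining the maximum.} Let $\rho$ be given by Lemma \ref{barrier} for $E=X\setminus W$ and $M=3$. Put
\[
w=(1-\epsilon)v+\epsilon\rho.
\]
Since $\theta_a\ge\theta_*$, this function is $\theta_a$-plurisubharmonic. By Lemma \ref{mixed} and \eqref{g}, on $E$ we have
\[
\MA_{\theta_a}(w)\ge(e^{-\epsilon}f_a)^{1-\epsilon}(3f_a)^\epsilon\omega^n\ge(3/e)^\epsilon f_a\omega^n.
\]
The last density is strictly larger than $f_a$ almost everywhere.

Set $\ell_0=\sup_W(w-u_a)$. The set $\{u_a+\ell_0<w\}$ is contained in $E$, so Lemma \ref{dom} gives $w-u_a\le\ell_0$ on $X$. Now
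\[
w-u_a=(1-\epsilon)(v-u_a)+\epsilon(\rho-u_a),
\]
and $|\rho-u_a|\le C$ on $W'$. Thus $\ell_0\le(1-\epsilon)\ell+C\epsilon$, and consequently
\begin{equation}\label{upper}
v-u_a\le\ell+C_1\epsilon\quad\text{on }W'.
\end{equation}

\emph{The Harnack estimate.} Put $z=\ell+C_1\epsilon-(v-u_a)$. By \eqref{upper}, $z\ge0$ on $W'$, and $\inf_Wz=C_1\epsilon$. The arithmetic-geometric mean inequality gives
\[
\Tr_{T_a}\pot z=n-\Tr_{T_a}(\theta_a+\pot v)\le n-ne^{-\epsilon/n}\le\epsilon.
\]
Because $T_a$ is K\"ahler on $W'$, the operator on the left is a constant multiple of its Laplace--Beltrami operator. It is in divergence form, with ellipticity controlled by \eqref{ell}.

Cover $\overline W$ by finitely many coordinate balls with connected union, whose fourfold enlargements lie in $W'$. On each ball $B_i$, the weak Harnack inequality \cite[Theorem 8.18]{GT} gives
\[
\int_{B_i}z\,\omega^n\le C\Big(\inf_{B_i}z+\epsilon\Big).
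\]
On at least one ball the infimum is at most $C_1\epsilon$. If $B_i$ meets $B_j$, then $\inf_{B_j}z\le|B_i\cap B_j|^{-1}\int_{B_i}z\,\omega^n$. Passing from ball to ball, we obtain $\int_Wz\,\omega^n\le C\epsilon$, which proves the proposition.
\end{proof}

\section{Smooth Convergence in the Parameter}\label{s4}

At this point \eqref{ell} is known for each $a$ separately. We now show that $\Lambda$ can be chosen uniformly near $a_0$.

\begin{lem}\label{C0}
As $a\to a_0$, we have $u_a\to u_{a_0}$ locally uniformly on $U$.
\end{lem}

\begin{proof}
For $\lambda=1$ this is \eqref{lip}. Assume that $\lambda=0$.

\emph{Convergence in $L^1$.} Write $a_0=(1-t)a+ta'$ with $a'\in\partial Q$, so that $t$ is comparable to $|a-a_0|$. Let $v=(1-t)u_a+tu_{a'}$. Lemma \ref{mixed} and \eqref{cC11} give
\[
\MA_{\theta_{a_0}}(v)\ge e^{(1-t)c(a)+tc(a')-c(a_0)}f_{a_0}\omega^n\ge e^{-Ct}f_{a_0}\omega^n.
\]
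Apply Proposition \ref{stab} at the fixed parameter $a_0$. On each large set $W$, the function $v-u_{a_0}$ is within $Ct$ of a constant in $L^1(W)$.

The normalized functions $u_a$, $a\in Q$, form a relatively compact subset of $L^1(X)$. In particular $\|v-u_a\|_{L^1(X)}\le Ct$. Every $L^1$ limit of $u_a$ as $a\to a_0$ therefore differs from $u_{a_0}$ by a constant. The limit has supremum zero, so it equals $u_{a_0}$.

\emph{Upper bound.} Since $u_{a_0}$ is continuous on $U$, Hartogs' lemma gives
\[
\limsup_{a\to a_0}\,\sup_K(u_a-u_{a_0})\le0
\]
for every compact $K\subset U$.

\emph{Lower bound.} Choose $C_2>0$ with $V_*\le V_{\theta_{a_0}}\le u_{a_0}+C_2$, and fix $0<\eta<1$. For $a$ close enough to $a_0$, we have $\theta_a\ge(1-\eta)\theta_{a_0}+\eta\theta_*$, and the set
\[
E=\{u_a<u_{a_0}-\eta\}
\]
satisfies $|E|\le\tau(2\eta^{-n})$. Let $\rho$ be the barrier for $E$ and $M=2\eta^{-n}$, and put
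\[
w=(1-\eta)u_{a_0}+\eta\rho-(C_2+1)\eta.
\]
This function is $\theta_a$-plurisubharmonic and $w\le u_{a_0}-\eta$. Hence $\{u_a<w\}\subset E$. On $E$, Lemma \ref{mixed} gives $\MA_{\theta_a}(w)\ge2g\,\omega^n$, and $2g>f_a$. By Lemma \ref{dom} and $u_{a_0}\le0$,
\[
u_a\ge w\ge u_{a_0}+\eta(V_*-C_0-C_2-1).
\]
Since $C_0$ is independent of $\eta$ and $V_*$ is locally bounded on $U$, the lemma follows.
\end{proof}

We use the following form of Savin's theorem \cite[Theorem 1.1]{Savin}. Let $\mathcal F(N,z,x)$ be nondecreasing in the real symmetric matrix $N$, with $\mathcal F(0,0,x)=0$ for $x$ in the unit ball. Assume that for $|N|,|z|\le\delta_0$ it is uniformly elliptic and of class $C^2$, with bounded derivatives. Then every viscosity solution of $\mathcal F(D^2z,z,x)=0$ with sufficiently small supremum norm satisfies $\|z\|_{C^{2,1/2}(B_{1/2})}\le\delta_0$. The smallness required depends only on the dimension, $\delta_0$ and these bounds.

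\begin{prop}\label{Cinfty}
For every open $W'\Subset U$ there is a ball $B\subset\frac12Q$ centered at $a_0$ such that the following hold.
\begin{enumerate}
\item[(i)] The inequalities \eqref{ell} hold for all $a\in B$ with a single $\Lambda$.
\item[(ii)] For every $k$, the map $a\mapsto u_a$ is bounded and continuous from $B$ to $C^k(W')$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B'\Subset U$ be a coordinate ball. On $\overline{B'}$ the data $\theta_a$, $F_a$, $c(a)$ depend continuously on $a$ in every $C^k$ norm. The linearization of \eqref{MA} at $u_{a_0}$ is $\Tr_{T_{a_0}}\pot-\lambda$, which is invertible with zero Dirichlet data. By the implicit function theorem, for $a$ near $a_0$ the equation \eqref{MA} has a solution $\tilde u_a$ on $B'$ with boundary values $u_{a_0}$, and $\tilde u_a\to u_{a_0}$ in $C^5(\overline{B'})$.

Write $\tilde T_a=\theta_a+\pot\tilde u_a$. The smooth function $z=u_a-\tilde u_a$ solves
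\[
{\det}_+\big((\tilde T_a)_{i\bar j}+z_{i\bar j}\big)-e^{\lambda z}\det(\tilde T_a)_{i\bar j}=0,
\]
where $\det_+$ is the determinant on semipositive hermitian matrices and is zero on all others. This operator satisfies Savin's hypotheses uniformly for $a$ near $a_0$. By Lemma \ref{C0}, $z\to0$ uniformly on $B'$. Thus $u_a$ is uniformly bounded in $C^{2,1/2}$ on the ball of half the radius.

The determinant of $T_a$ is uniformly bounded below there, so \eqref{ell} holds on that ball. Schauder estimates give uniform bounds on all higher derivatives on a smaller ball. A finite cover of $\overline{W'}$ proves (i) and the boundedness in (ii), on a neighborhood of $\overline{W'}$. Finally, Lemma \ref{C0} applies with any point of $B$ in place of $a_0$. Interpolation with the uniform bounds gives the continuity in (ii).
\end{proof}

\section{Second Differences and Regularity}\label{s5}

\subsection{Second Differences in \texorpdfstring{$L^1$}{L1}}
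Let $W_2$ be a large set. For $\lambda=0$, let $\hat u_a$ be $u_a$ minus its mean over $W_2$. For $\lambda=1$, let $\hat u_a=u_a$.

\begin{prop}\label{second}
There are a ball $B$ centered at $a_0$ and a constant $C$ such that
\[
\|\hat u_{a+b}+\hat u_{a-b}-2\hat u_a\|_{L^1(W_2)}\le C|b|^2\qquad\text{whenever }a\pm b\in B.
\]
\end{prop}

Use the subscripts $\pm$ for the parameters $a\pm b$, and put $v=\frac12(u_++u_-)$. The two values of $\lambda$ need different arguments.

\begin{proof}[Proof for $\lambda=0$]
By Lemma \ref{mixed} and \eqref{cC11},
\[
\MA_{\theta_a}(v)\ge e^{\frac12(c_++c_-)-c(a)}f_a\omega^n\ge e^{-C|b|^2}f_a\omega^n.
\]
Choose $W_2\Subset W'\Subset U$. Take $B$ as in Proposition \ref{Cinfty}, and small enough that $C|b|^2\le\frac12$. Proposition \ref{stab} shows that $v-u_a$ is within $C|b|^2$ of a constant in $L^1(W_2)$, uniformly in $a$. Subtracting the mean gives the claim.
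\end{proof}

\begin{proof}[Proof for $\lambda=1$]
Take $B\subset\frac12Q$. By Lemma \ref{concave}, $h=u_a-v\ge0$. Since $F_a$ is affine, $f_a=e^h\sqrt{f_+f_-}$. Each density in \eqref{MA} integrates to the volume of its class. Using $h\le e^h-1$, we obtain
\begin{align*}
\int_Xh\sqrt{f_+f_-}\,\omega^n
&\le\Vol(a)-\int_X\sqrt{f_+f_-}\,\omega^n\\
&=\Vol(a)-\tfrac12\big(\Vol(a+b)+\Vol(a-b)\big)\\
&\qquad+\tfrac12\int_X\big(\sqrt{f_+}-\sqrt{f_-}\big)^2\omega^n.
\end{align*}
The volume terms contribute at most $C|b|^2$ by (R3). By \eqref{g} and \eqref{lip},
\[
\big(\sqrt{f_+}-\sqrt{f_-}\big)^2\le g\,|\log f_+-\log f_-|^2\le Cg\,(L-V_*)^2|b|^2.
\]
The function $g(L-V_*)^2$ is integrable by H\"older's inequality, because $g\in L^p$ and $L,V_*$ belong to every $L^q$ with $q<\infty$. Finally, $f_\pm$ are uniformly bounded below on $W_2$ by \eqref{lip}. Hence $\|h\|_{L^1(W_2)}\le C|b|^2$.
\end{proof}

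\subsection{Regularity in the Parameter}

\begin{lem}\label{banach}
Let $\Phi$ be a continuous map from a ball $B\subset\R^m$ to a real Banach space $Y$. Suppose that
\[
\|\Phi(a+b)+\Phi(a-b)-2\Phi(a)\|\le M|b|^2\qquad(a\pm b\in B).
\]
Then $\Phi$ is differentiable and its derivative is $M$-Lipschitz.
\end{lem}

\begin{proof}
Let $\xi\in Y^*$ have norm at most one, and put $\varphi=\xi\circ\Phi$. The function $\varphi+M|a|^2/2$ is convex, and $\varphi-M|a|^2/2$ is concave. Hence $\nabla\varphi$ exists and is $M$-Lipschitz, and
\[
|\varphi(a+tb)-\varphi(a)-t\nabla\varphi(a)\cdot b|\le\tfrac12Mt^2|b|^2.
\]
Taking the supremum over $\xi$ shows that $(\Phi(a+tb)-\Phi(a))/t$ is Cauchy as $t\to0$. Its limit is linear in $b$. The Taylor estimate and the Lipschitz bound for this limit follow in the same way from those for $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose open sets $W\Subset W_1\Subset W_2\Subset W'\Subset U$ with $W_2$ large. Take a ball $B$ on which Propositions \ref{Cinfty} and \ref{second} hold. By Lemma \ref{banach}, the map $a\mapsto\hat u_a$ is Lipschitz from $B$ to $L^1(W_2)$.

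We use the following standard interior estimate \cite[Theorems 6.2 and 9.20]{GT}. If $P$ is a uniformly elliptic second-order linear operator with bounded coefficients in every $C^k(\Omega)$, and $\Omega'\Subset\Omega$, then
\begin{equation}\label{interior}
\|z\|_{C^k(\Omega')}\le C_k\big(\|z\|_{L^1(\Omega)}+\|Pz\|_{C^k(\Omega)}\big).
\end{equation}
On $U$, equation \eqref{MA} reads
\begin{equation}\label{log}
\log(T_a^n/\omega^n)=\lambda\hat u_a+F_a+c(a).
\end{equation}

\emph{First differences.} Subtract \eqref{log} at two parameters $a,a'\in B$. The function $z=\hat u_{a'}-\hat u_a$ satisfies
\[
\int_0^1\Tr_{(1-s)T_a+sT_{a'}}\big(\theta_{a'}-\theta_a+\pot z\big)\,ds-\lambda z=F_{a'}-F_a+c(a')-c(a).
\]
By Proposition \ref{Cinfty}, this has the form $Pz=R$ on $W_2$, with $P$ as above and $\|R\|_{C^k(W_2)}\le C_k|a-a'|$. The $L^1$ Lipschitz bound and \eqref{interior} give
\begin{equation}\label{first}
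\|\hat u_{a'}-\hat u_a\|_{C^k(W_1)}+\|T_{a'}-T_a\|_{C^k(W_1)}\le C_k|a-a'|
\end{equation}
for every $k$.

\emph{Second differences.} Taylor's formula for $\log\det$ and \eqref{first} give
\[
\log(T_\pm^n/T_a^n)=\Tr_{T_a}(T_\pm-T_a)+R_\pm,\qquad\|R_\pm\|_{C^k(W_1)}\le C_k|b|^2.
\]
Add these two identities and use \eqref{log}. Because $\theta_a$ and $F_a$ are affine, the function $z=\hat u_++\hat u_--2\hat u_a$ satisfies
\[
\Tr_{T_a}\pot z-\lambda z=c_++c_--2c(a)-R_+-R_-.
\]
By \eqref{cC11}, the right side is $O(|b|^2)$ in every $C^k(W_1)$. Proposition \ref{second} and \eqref{interior} yield
\[
\|z\|_{C^k(W)}\le C_k|b|^2.
\]
Lemma \ref{banach} now shows that $a\mapsto\hat u_a$ is $C^{1,1}$ from $B$ to $C^k(W)$ for every $k$. The assertions for $T_a$ and for $u_a-u_a(x_0)=\hat u_a-\hat u_a(x_0)$ follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CY}]
Choose smooth representatives depending linearly on the class. Apply Theorem \ref{main} on the big cone with $\lambda=0$, $D=\varnothing$ and $e^{F_a}\omega^n=\mu$. The estimate is Taylor's formula.

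If $X$ is Calabi--Yau, take $\mu$ to be its Ricci-flat volume form. Then $T_\alpha$ is Yau's metric whenever $\alpha$ is K\"ahler. A flop $X\dashrightarrow X'$ of Calabi--Yau manifolds is an isomorphism in codimension one and preserves $\mu$. Closed positive $(1,1)$-currents extend uniquely across analytic sets of codimension at least two. The flop therefore identifies these currents on the two manifolds, together with their non-pluripolar measures, and it preserves volumes of classes. By uniqueness in (R1), $T_\alpha$ is the transform of Yau's metric on $X'$ whenever $\alpha$ corresponds to a K\"ahler class on $X'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pairs}]
Let $\Theta_j$ be the curvature form of the chosen metric on $\mathcal O(D_j)$, so that $\pot\log|s_j|^2=2\pi[D_j]-\Theta_j$. Apply Theorem \ref{main} with
\[
\lambda=1,\qquad\theta_a=-\Ric(\omega)+\sum_ja_j\Theta_j,\qquad F_a=-\sum_ja_j\log|s_j|^2.
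\]
The klt condition says that $e^{F_a}$ is integrable. Equation \eqref{MA} is the K\"ahler--Einstein equation $\Ric(T_a)=-T_a+2\pi[\Delta_a]$.
\end{proof}

\subsection{Harmonic Forms on the Ample Locus}

\begin{proof}[Proof of Theorem \ref{hodge}]
Write $T=T_\alpha$, $H=H_\alpha(\gamma)$ and $U=\Amp(\alpha)$. For small $t$ we have $U\subset\Amp(\alpha+t\gamma)$.

(i) Normalize the potentials at a fixed point of $U$ and differentiate them using Theorem \ref{main}. This expresses $H$ as a smooth representative of $\gamma$ plus $\pot$ of a smooth function on $U$. In particular $H$ is closed. Differentiating $T_{\alpha+t\gamma}^n=\Vol(\alpha+t\gamma)\mu$ gives
\[
\Tr_TH=\frac{d}{dt}\Big|_{t=0}\log\Vol(\alpha+t\gamma),
\]
which is constant on $U$. By the K\"ahler identities, a closed $(1,1)$-form of constant trace is coclosed.

(ii) Put $T_\pm=T_{\alpha\pm t\gamma}$ and $S_t=\frac12(T_++T_-)$. On $U$, consider the endomorphism $N_t=\frac12S_t^{-1}(T_+-T_-)$. It is self-adjoint with respect to $S_t$, with eigenvalues in $(-1,1)$. We have
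\[
2\log\frac{S_t^n}{\mu}-\log\big(\Vol(\alpha+t\gamma)\Vol(\alpha-t\gamma)\big)=-\log\det(I-N_t^2)\ge\Tr(N_t^2).
\]
The current $S_t$ is positive and lies in $\alpha$, so $\int_US_t^n\le\Vol(\alpha)$. By Jensen's inequality,
\[
\int_U\Tr(N_t^2)\,\mu\le\log\frac{\Vol(\alpha)^2}{\Vol(\alpha+t\gamma)\Vol(\alpha-t\gamma)}.
\]
By Theorem \ref{main}, $N_t/t\to T^{-1}H$ pointwise. With the convention $|H|_T^2=\Tr((T^{-1}H)^2)$, Fatou's lemma gives the stated inequality. Its right side is finite by (R3).

(iii) If $H=0$, then $\gamma$ restricts to zero in $H^2(U,\R)$ by (i). Put $Z=X\setminus U$. The kernel of $H^2(X,\R)\to H^2(U,\R)$ is the image of $H^2(X,U;\R)\cong H_{2n-2}(Z,\R)$. It is therefore spanned by the classes of the prime divisors in $Z$.

Conversely, let $E\subset Z$ be a prime divisor. For $t\ge0$, the function $\Vol(\alpha+t\{E\})^{1/n}$ is nondecreasing and concave, and its derivative at zero vanishes by (R3). It is thus constant. The current $T+t[E]$ has non-pluripolar measure $\Vol(\alpha)\mu$, so uniqueness in (R1) gives
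\[
T_{\alpha+t\{E\}}=T+t[E].
\]
On $U$ this does not depend on $t$. Hence $H_\alpha(\{E\})=0$, and linearity finishes the proof.
\end{proof}

\begin{example}\label{sharp}
Let $X$ be the blow-up of $\mathbb P^2$ at a point, with exceptional curve $E$, and let $h$ be the pullback of the class of a line. For $|t|<1$, put $\alpha_t=h-t\{E\}$ and $t_+=\max\{t,0\}$. The positive part of $\alpha_t$ is $h-t_+\{E\}$, which is not differentiable at $t=0$. On $\Amp(h)=X\setminus E$ we have
\[
T_{\alpha_t}^2=(1-t_+^2)\mu.
\]
Thus $t\mapsto T_{\alpha_t}(x)$ fails to be twice differentiable at $t=0$ for every $x\in X\setminus E$.

Rescaling does not help. A line disjoint from $E$ has area one for every $t$. If $\kappa(t)T_{\alpha_t}$, with $\kappa>0$, were twice differentiable in $C^0_{\rm loc}(X\setminus E)$, then integration over this line would show that $\kappa$ is twice differentiable. So would be $T_{\alpha_t}$, a contradiction.

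Products with $\mathbb P^{n-2}$ give examples in every dimension $n\ge2$. For a Ricci-flat example, resolve a K3 surface with one node, and let $\alpha$ be the pullback of a K\"ahler class. If $C$ is the exceptional curve, then $\Vol(\alpha-t\{C\})=\alpha^2-2t_+^2$ for small $t$, and twice differentiability fails in the same way.
\end{example}

\begin{remark}
Corollary \ref{CY} also holds when $X$ is in Fujiki's class $\mathcal C$, for classes in $H^{1,1}_{BC}(X,\R)$. As in \cite[Section 5]{GM}, choose a K\"ahler modification $\pi:Y\to X$ which is an isomorphism over $\Amp(\alpha)$ and satisfies $\pi^{-1}(\Amp(\alpha))\subset\Amp(\pi^*\alpha)$. The logarithm of the density of $\pi^*\mu$ is a smooth function plus logarithmic terms along the exceptional divisor. Theorem \ref{main} applies to the classes $\pi^*(\alpha+\gamma)$, with $D$ equal to that divisor.
\end{remark}

\end{document}
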